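\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[mathscr]{euscript}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\CS}{\mathcal S}
\newcommand{\CP}{\mathcal P}
\newcommand{\lang}{\mathcal L_X}
\newcommand{\In}{\operatorname{In}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\ar}[1]{\xrightarrow{#1}}

\title{Sofic shifts conjugate to renewal systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which irreducible sofic shifts are conjugate to renewal systems, and we prove that this property is decidable. The criterion is a condition on periodic points, stated inside the Boolean algebra generated by the follower sets. For mixing shifts of almost finite type, it reduces to counting periodic orbits in the Fischer cover. As a consequence, every irreducible sofic shift is flow equivalent to a renewal system.
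\end{abstract}

\maketitle

\section{Introduction}

A renewal system consists of all bi-infinite concatenations of words from a finite list. Every renewal system is irreducible and sofic, but being a renewal system is not preserved by conjugacy. The study of these systems up to conjugacy began with Adler, who asked whether they represent all irreducible shifts of finite type. Goldberger, Lind and Smorodinsky \cite{GLS} showed that entropy gives no obstruction, and Hong and Shin \cite{HS} treated entropy and period together. Johansen \cite{Joh} studied the same question for flow equivalence and realised many values of the Bowen--Franks invariant.

Among irreducible sofic shifts there are obstructions: Williams \cite{Wil} found one that is not conjugate to any renewal system. Restivo \cite{Res} proved that one can decide whether a sofic shift is \emph{equal} to a renewal system. This leaves the problem of telling which sofic shifts are \emph{conjugate} to one. As far as we know, neither a characterisation nor a decision procedure has been given.

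Theorem~\ref{main} provides both. Roughly speaking, an irreducible sofic shift is conjugate to a renewal system exactly when one can select one intersection of follower sets at each phase of each short periodic orbit, so that every word can be read while passing regularly through the selected sets. For shifts of finite type the condition holds automatically, so the theorem includes a positive answer to Adler's question. Its substance lies in the strictly sofic case. For instance, a mixing shift of almost finite type is conjugate to a renewal system if and only if each periodic orbit of length $n$ lies under at most $n$ periodic orbits of the Fischer cover (Corollary~\ref{AFT}). Up to flow equivalence there is no obstruction at all (Corollary~\ref{flow}).

Our criterion is phrased in the language of Boava, de Castro, Gon\c{c}alves and van Wyk \cite{BCGW}. They study conjugacy through the Boolean algebra generated by the sets $C(\alpha,\beta)=\{\beta x:\alpha x,\beta x\text{ are allowed}\}$, on which words act partially by changing prefixes. From this viewpoint, a renewal system is given by one set in the Boolean algebra and finitely many words that map it into itself. A conjugacy turns this set into a finite family of sets, and our task is to find a conjugacy that merges such a family back into one set. The vertices of the covers of Fischer \cite{Fis} and Krieger \cite{Kri84} are single follower sets, whereas the sets that arise here are intersections of them. The resulting graph is part of Conway's universal automaton \cite{Con}. We also use Krieger's marker lemma \cite{Kri82} and the method, going back to Hedlund \cite{Hed}, of recoding by exchanging non-overlapping words.

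The main difficulty is that membership in a follower set cannot be tested in a bounded window. If a conjugacy makes a new concatenation legal, it also makes legal all sequences that look the same locally. These must be factorised too, which creates further concatenations. We stop this process by encoding, in the length of one word, the place where the next word ends.

The paper is organised as follows. Section~\ref{s:prelim} fixes notation and states the criterion. In Section~\ref{s:cut}, we show that the criterion yields a finite family of sets, called a cut system. In Section~\ref{s:one}, we recode so that all but one of these sets are determined locally, and in Section~\ref{s:merge} we merge them. Section~\ref{s:main} contains the main theorem and its consequences.

\section{Preliminaries}\label{s:prelim}

In this section, we recall what we need from symbolic dynamics and introduce the graph on which the criterion is stated. Throughout, alphabets are finite, subshifts are two-sided, and $X\subseteq\mathscr A^{\mathbb Z}$ is an irreducible sofic shift with language $\lang$.

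\subsection{Symbolic dynamics}

We refer to \cite{LM} for standard facts. A \emph{position} of a word or sequence is a place between two letters, or an end. It divides a point of $X$ into a \emph{past} and a \emph{future}. For a word or past $p$, the \emph{follower set} $F_p$ consists of the futures that can follow $p$. A word $m$ is \emph{synchronising} if $F_{pm}=F_m$ whenever $pm\in\lang$. Two words are \emph{equivalent} if replacing one by the other never changes membership in $\lang$. There are finitely many follower sets and finitely many equivalence classes.

The \emph{Fischer cover} has the vertices $F_m$, for $m$ synchronising, and an edge labelled $a$ from $F_m$ to $F_{ma}$. We denote its period by $q$. It is a conjugacy invariant.

For a finite set $L$ of non-empty words, the \emph{renewal system} $X(L)$ is the set of all bi-infinite concatenations of words of $L$, in all alignments.

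We use the marker lemma \cite[Lemma~10.1.8]{LM} in the following form. For every $M$ there is a clopen set $H\subseteq X$ such that, calling $i$ a \emph{marker} of $x$ when $\sigma^i(x)\in H$, distinct markers are at least $M$ apart, and $x_{[a,b]}$ has a period less than $M$ whenever $(a-M,b+M)$ contains no marker.

\subsection{States and selectors}

A \emph{state} is a non-empty set of the form $A(\CP)=\bigcap_{p\in\CP}F_p$, where $\CP$ is a non-empty set of pasts. There are finitely many states, and they belong to the Boolean algebra that \cite{BCGW} attaches to the one-sided shift of futures. As in that paper, put $r(A,w)=\{f:wf\in A\}$. This set is a state or is empty. We write $A\ar{w}B$ if $wB\subseteq A$. Note that
\begin{equation}\label{pasts}
\CP w\subseteq\CP'\quad\text{implies}\quad A(\CP)\ar{w}A(\CP').
\end{equation}

Fix a synchronising word $m$. If $w$ ends with $m$, then $r(A,w)$ is either $F_m$ or empty. Consider the graph with an edge labelled $a$ from $A$ to $B$ whenever $A\ar aB$, and let $\CS$ be the strongly connected component of $F_m$. It contains the Fischer cover and presents $X$. For $A,B\in\CS$ and a non-empty word $w$, we have $A\ar wB$ if and only if $w$ labels a path from $A$ to $B$. Indeed, such a path can pass through the states $r(A,w')$, where $w'$ is a proper prefix of $w$.

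A closed path at $F_m$, followed by a closed path of the Fischer cover ending with $m$, has the label of a closed path of the Fischer cover. Hence $\CS$ has period $q$. Let $\CS_0$ be the cyclic class containing $F_m$.

Put $M=q|\CS|+1$, and call a word or sequence \emph{repetitive} if it has a period less than $M$. A position in a repetitive word of length at least $2M$ determines a repetitive sequence: continue the word periodically and place the origin at that position.

\begin{definition}
A \emph{selector} assigns a state $B_x\in\CS_0$ to each repetitive $x\in\mathscr A^{\mathbb Z}$. Let $n\geq2M$. A path in $\CS$ \emph{obeys} the selector with bound $n$ if every repetitive factor of length $n$ of its label has a position at which the path is at $B_x$, where $x$ is the sequence determined by that position. We say that $X$ satisfies $(\mathrm S_n)$ if, for some selector, every word of $X$ labels such a path.
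\end{definition}

\section{Cut systems}\label{s:cut}

In this section, we turn a selector into a rule for cutting all points of $X$ into short words. We then construct the words used for recoding in the next two sections.

\subsection{From selectors to cut systems}

Let $K$ be a finite set of \emph{types}. Suppose that each $k\in K$ is given a state $A_k$ and sets of letters $\In(k)$ and $\Out(k)$. We write $k\ar wk'$ if $w$ begins in $\Out(k)$, ends in $\In(k')$ and satisfies $wA_{k'}\subseteq A_k$. This relation is transitive. It depends only on the equivalence class of $w$ and on its first and last letters.

A type $j$ is \emph{exact} if two conditions hold: for $ab\in\lang$, we have $a\in\In(j)$ if and only if $b\in\Out(j)$; and $F_p=A_j$ for every past $p$ ending in $\In(j)$. A position preceded by $\In(j)$ or followed by $\Out(j)$ is then called a \emph{$j$-position}, or an \emph{exact position}. Since $A_k$ is an intersection of follower sets,
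\begin{equation}\label{split}
k\ar{ww'}k'\quad\text{implies}\quad k\ar wj\ar{w'}k'
\end{equation}
whenever $w$ and $w'$ meet at a $j$-position.

\begin{definition}
These data form a \emph{cut system} if the following hold.
\begin{enumerate}[(C1)]
\item The sets $\In(k)$ are pairwise disjoint, and so are the sets $\Out(k)$. If $k\neq k'$, $a\in\In(k)$ and $b\in\Out(k')$, then $ab\notin\lang$.
\item There is a distinguished exact type $v$. A \emph{loop} is a word of $X$ whose $v$-positions are precisely its two ends.
\item There is $N$ such that every loop has a \emph{chain}, that is, a factorisation $v\ar{w_1}k_1\ar{w_2}\cdots\ar{w_l}v$ with each $|w_i|$ at most $N$ and divisible by $q$. Every type occurs in a chain.
\end{enumerate}
\end{definition}

Loops can be concatenated freely, their concatenations are dense in $X$, and the greatest common divisor of their lengths is $q$. For each $k\neq v$, we fix a loop $b_ke_k$ with $v\ar{b_k}k\ar{e_k}v$, taken from a chain. It follows that $k\ar wk'$ always implies $q\mid|w|$.

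\begin{proposition}\label{exists}
If $X$ is infinite and satisfies $(\mathrm S_n)$, then some higher block presentation of $X$ has a cut system.
\end{proposition}

\begin{proof}
Extending $m$ to the left, we may assume that it is not repetitive. Take markers for $M$. Choose distinct numbers $j(A)\in[0,M)$, for $A\in\CS$, such that paths of length $j(A)$ from $A$ end in $\CS_0$. The \emph{block} of a position is the word of length $2R$ centred at it. We take $R>|m|+M$ so large that the block determines the markers within distance $M$, and that there are none if the block is repetitive.

Fix a block $v$ whose left half ends with $m$. We attach a state $B_k$ to some blocks $k$, as follows. Put $B_v=F_m$. If $k$ is repetitive, let $B_k$ be the state selected for its centre. Otherwise, if there is a marker $j(A)$ letters to the left of the centre, let $B_k=r(A,w)$, where $w$ consists of those letters, provided that this set is non-empty.

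Consider two consecutive positions of a point $x$ with block $v$. By compactness, $x$ labels a bi-infinite path obeying the selector. We build a new path between the two positions. Start at $F_m$ and, on reading $a$, move from $A$ to $r(A,a)$. Whenever the block is repetitive and the old path is at the selected state, move to that state instead; call this a \emph{drop}. By induction, each state of the new path contains the corresponding state of the old one. No drop occurs along an occurrence of $m$, so the new path ends at $F_m$.

At each drop, the new path is at the state attached to the block. The same holds $j(A)$ letters after a marker at which it is at $A$, because there are no drops in between. Every long interval contains a marker or a long repetitive factor. So these agreements occur with bounded gaps, and they occur in $\CS_0$.

Pass to the presentation by words of length $2R+1$. Let $K$ consist of the blocks at which such an agreement occurs. Let $\In(k)$ and $\Out(k)$ consist of the new letters that end and begin with $k$, respectively. Let $\CP_k$ consist of the new pasts ending in $\In(k)$ whose underlying past, up to the centre of $k$, has a follower set containing $B_k$. Put $A_k=A(\CP_k)$.

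Suppose that $w$ joins consecutive agreements with blocks $k$ and $k'$. The state $B_{k'}$ contains the future of $x$ at the second agreement, and hence a future beginning with the right half of $k'$. Thus $\CP_kw\subseteq\CP_{k'}$, and \eqref{pasts} gives (C3). Condition (C1) is clear, and $v$ is exact because $m$ is synchronising.
\end{proof}

\subsection{Gadgets}\label{gadgets}

Fix a cut system on $X$. If there are finitely many loops, then $X$ is the renewal system that they generate. We assume from now on that there are infinitely many.

\begin{lemma}\label{count}
There are a finite set $\Delta$ of loops and numbers $1\leq\lambda_0<\lambda$ with the following properties for all large $n$. At most $\lambda_0^n$ words of length $n$ in $\lang$ have no $v$-position. If $q\mid n$, then $\Delta^*$ contains at least $\lambda^n$ words of length $n$.
\end{lemma}

\begin{proof}
Words without a $v$-position label paths in a proper subgraph of the Fischer cover. Their growth rate is therefore less than $e^{h(X)}$, and we choose $\lambda_0<\lambda<\lambda_1<e^{h(X)}$ above it.

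Every word extends to a concatenation of loops by adding boundedly many letters. So the sum of $\lambda_1^{-|w|}$ over all such concatenations diverges, and the sum over single loops is at least $1$. Hence $\sum_{w\in\Delta}\lambda^{-|w|}>1$ for some finite $\Delta$, whose lengths we may assume to have greatest common divisor $q$. Now apply the Perron--Frobenius theorem to the bouquet of these loops.
\end{proof}

In each of the next two sections we specify, for every large $W$, a finite set of \emph{left words}. A left word $t$ is either empty, of type $v$, or is a word of length at least $W$ that has no $v$-position, ends in $\In(k)$ and satisfies $te_k\in\lang$. In the second case its type is $k$, and it has a \emph{connector} $c_t$. This is a word equivalent to $te_k$ whose only $v$-position is its end. The empty word has the empty connector.

\emph{Right words} $t'$ are defined symmetrically, with connectors $c'_{t'}$ equivalent to $b_kt'$. As there are finitely many equivalence classes, all connectors can be taken from a finite set independent of $W$. Let $\kappa$ bound their lengths.

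Choose distinct loops $\alpha,\delta,\omega$ outside $\Delta$. Choose one further loop $\beta_t$ for each possible combination of the type, connector and equivalence class of $t$. Let $T\geq2\kappa$ bound the lengths of all these loops and of those in $\Delta$.

Equivalent words of $X$ have congruent lengths modulo $q$. So, by Lemma~\ref{count}, for large $W\geq T$ we can choose distinct words $D(t,t')\in\Delta^*$ such that the \emph{gadget}
\[
g(t,t')=c_t\,\alpha\,\beta_t\,\delta\,D(t,t')\,\omega\,c'_{t'}
\]
has length $|t|+|t'|$ whenever $t$ and $t'$ are not both empty.

The part from $\alpha$ to $\omega$ is the \emph{core}. Two occurrences of cores cannot overlap. In a point of $X$, the loop containing a non-empty connector is called its \emph{carrier}, and it may be infinite. Distinct occurrences of gadgets whose carriers are longer than $T$ are disjoint.

\section{Reduction to one inexact type}\label{s:one}

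In this section, we show that all the types which are not exact can be replaced by a single type.

\subsection{Junctions and runs}

Here we take all left and right words of length $W$, and we use gadgets for all pairs of them, including pairs of equal types. Given $x\in X$, replace each gadget $g(t,t')$ whose carriers are longer than $T$ by $tt'$, and record a \emph{junction} between $t$ and $t'$. The map $x\mapsto\hat x$ obtained in this way is a conjugacy onto its image $\hat X$.

A junction is \emph{visible} if $t$ and $t'$ have different types. By (C1), visible junctions can be read from the letters alone. The junctions and $v$-positions divide $\hat x$ into \emph{runs}. If a run $\rho$ lies between two junctions and has types $k,k'$ at its ends, then $b_k\rho e_{k'}$ is a loop.

Choose $S>2W+T$ so large that $[S,2S)$ contains $2N+2$ disjoint intervals of $N$ integers. Name them $P$, $Q$, $P_j$ and $Q_j$, for $0\leq j<N$. The \emph{class} of a run is the interval containing its length, or $G$ if its length is at least $2S$. A run of class $Q$ has \emph{index} $j$ if its length is $\min Q+j$, and likewise for $P$.

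A \emph{left signal} consists of three consecutive runs, separated by visible junctions. The first has class $Q$ or $G$, the second has class $Q_j$, and the third has class $Q$ and index $j$. It \emph{announces} the junction at its right end. A \emph{right signal} is the mirror image, with $P$ in place of $Q$, and announces the junction at its left end.

The \emph{right class prescribed} for a run is $Q_j$ if the next run has class $Q$ and index $j$ and the junction between them is not announced by a left signal. Otherwise it is $Q$. The left class prescribed for a run is defined symmetrically, with $P$.

\begin{definition}
A \emph{decomposition} of a run $\rho$ with end types $k,k'$ is a factorisation $\rho=\pi\mu_1\cdots\mu_l\theta$, with $l\geq0$ and $|\mu_i|\geq2S$, such that
\[
v\ar{b_k\pi}k_0\ar{\mu_1}\cdots\ar{\mu_l}k_l\ar{\theta e_{k'}}v .
\]
We require each of $\pi$ and $\theta$ to be empty or to have its length in the class prescribed on its side. A \emph{flaw} of $\hat x$ is a $v$-position, an invisible junction that is not announced, or an end of a run that lies between two junctions and has no decomposition.
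\end{definition}

By (C3), a run of length at least $6S$ between two junctions always has a decomposition. Hence flaws are determined locally.

Far from flaws, every run has length at least $S$, and a run of class $Q_j$ is followed by a run of class $Q$ and index $j$. Thus two consecutive visible junctions at a distance in $Q_j$ force a junction $\min Q+j$ letters further on. The mirror statement holds for $P_j$, and every invisible junction is forced in one of these ways. Therefore, far from flaws, all junctions are determined locally by the letters.

\subsection{Splicing}

Let $R>6S$ be a large constant, to be fixed below. In this subsection, we only consider points whose loops are all finite.

Consider a past $p$ of $\hat X$ ending in $\In(k)$, with $k\neq v$, and treat its last run as complete. That run is \emph{closed} in either of two cases. If it is shorter than $6S$, we require a decomposition with $\theta$ empty. Otherwise we require $v\ar wk$, where $w$ is the run, preceded by the appropriate word $b_{k_0}$ if it starts at a junction.

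We call $p$ \emph{eligible} if it ends with a closed run or with a left signal, and its last $R$ letters contain no flaw when only signals inside $p$ are counted. The final position is not required to be visible or announced. Eligible futures are defined symmetrically.

The \emph{splice} of an eligible past $p$ and an eligible future $f$ is the sequence $pf$. It has a junction at the origin exactly when the two types differ, $p$ ends with a left signal, or $f$ begins with a right signal. A \emph{cut} of $\hat x$ is a position at which $\hat x$ is a splice.

\begin{lemma}\label{splice1}
Every splice belongs to $\hat X$ and has no flaw within distance $R$ of the origin.
\end{lemma}

\begin{proof}
Let $t$ and $t'$ be the words of length $W$ adjacent to the origin. Decode the rest of $p$ and $f$, and place $g(t,t')$ or $tt'$ between them, according to whether there is a junction. The new loops are words of $X$, by the choice of the connectors or by transitivity. They are longer than $T$, and their outer ends are unchanged. So this point of $X$ is mapped to the splice.

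Suppose that there is a junction at the origin. It is visible or announced. The last run of $p$ keeps its decomposition, because either $\theta$ is empty or a left signal keeps the prescribed class equal to $Q$. The same holds for the first run of $f$. Nothing else changes, except that new signals may appear, and these cannot create flaws.

Suppose that there is no junction. Then two closed runs merge into a run of class $G$. If it is shorter than $6S$, it is decomposed by concatenating the two decompositions. The last run of $p$ did not have class $Q$, so the class prescribed for its predecessor is unchanged. If it belonged to a right signal inside $p$, it was the outer run of that signal, which is allowed to have class $G$. The argument for $f$ is symmetric.
\end{proof}

\begin{lemma}\label{cuts1}
There is a constant $C$ such that any $C$ consecutive runs, sufficiently far from flaws, contain a cut.
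\end{lemma}

\begin{proof}
If a decomposition has at least two non-empty factors, then a position between them is a cut. Indeed, both parts are closed. The left part does not have class $Q$. If the run was the outer run of a right signal, its prescribed left class is $P$, so the left part has class $P$ or $G$ and the signal survives. The right part is treated symmetrically. We may thus assume that each run is a single factor $\pi$, $\mu$ or $\theta$.

Call a junction \emph{plain} if it is visible and does not separate two runs of class $Q$ or two runs of class $P$. Every other junction is announced. A past ending with a closed run or a left signal is eligible, unless a non-plain junction in it depends on a right signal that extends beyond its end. The mirror statement holds for futures.

Suppose that a junction $J_0$, away from the ends of the given runs, is not plain. By symmetry, assume that it is announced from the left. Let $J_1,J_2,\ldots$ be the following junctions. Let $i\geq0$ be least such that $J_i$ is announced from the right or is not followed by a factor $\pi$.

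We have $i\leq2$. Otherwise $J_1$ and $J_2$ would be plain, the three runs after $J_0$ would have classes $P,P_j,P$, and they would announce $J_0$. The past at $J_i$ is eligible, by the choice of $i$. The future at $J_i$ begins with a closed run or a right signal, and no left signal contains $J_i$ in its interior. For $i>0$ this is because $J_i$ follows a factor $\pi$, and for $i=0$ it is because the junctions inside a signal are plain. Hence $J_i$ is a cut.

Finally, suppose that all these junctions are plain. A factor $\pi$ or $\mu$ followed by a factor $\theta$ or $\mu$ then gives a cut. If this never happens, there is a long sequence of factors $\theta$ or a long sequence of factors $\pi$. In the first case the classes alternate between $Q$ and the $Q_j$. So some left signal is followed by a factor $\theta$, which gives a cut. The second case is symmetric.
\end{proof}

\begin{proposition}\label{one}
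A shift with a cut system and infinitely many loops is conjugate to a shift with a cut system in which at most one type is not exact.
\end{proposition}

\begin{proof}
Let $R_0$ be large. Obtain $x'$ from $\hat x$ by erasing the junctions and replacing each letter adjacent to a flaw by the word of $x$ of length $2R_0+1$ centred at that letter. Junctions near a flaw are recorded in the new letters, and the other junctions are determined by the old letters. So $x\mapsto x'$ is a conjugacy onto a shift $X'$. We now fix $R>2R_0+W$, with $R>6S$.

For each word $k$ of length $2R_0$ centred at a flaw, introduce a type $k$. Let $\In(k)$ and $\Out(k)$ consist of the new letters ending and beginning with $k$. The word $k$ contains a $v$-position, so two points of $X$ can be glued along it. Each letter of $x'$ is determined by the letters of $x$ within distance $R_0$. Hence $k$ is exact, with $A_k$ the set of all futures beginning in $\Out(k)$. Flaws occur, for example inside $\alpha\alpha$, and we distinguish one of these types.

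Introduce one more type $0$, with $\In(0)=\Out(0)$ the set of old letters. Condition (C1) holds. An eligible past of $\hat X$ determines a past of $X'$. Let $\CP$ be the set of these pasts, and put $A_0=A(\CP)$. By Lemma~\ref{splice1}, any $p\in\CP$ can be followed by the future of $x'$ at any cut.

It remains to construct chains. Call a run \emph{long} if it is longer than $4R$, and fix a chain for the loop associated with each long run. The positions of this chain at distance greater than $R$ from both ends of the run are cuts. We retain these cuts, together with all cuts that neither lie in a long run nor bound one. By Lemma~\ref{cuts1}, flaws and retained cuts occur with bounded gaps. Discard some cuts so that the remaining ones are at least $5R$ apart, keeping the gaps bounded.

Let $w$ be the word of $x'$ between consecutive remaining cuts $a<b$, with no flaw between them. We claim that $\CP w\subseteq\CP$. Splice any eligible past with the future at $a$. The conditions for eligibility at $b$ are unchanged, except possibly for closedness of the last run when this run reaches back to $a$. In that case the run is long, so $a$ and $b$ belong to the same chain, and closedness follows by transitivity.

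By \eqref{pasts}, we get $0\ar w0$. If $w$ leads from a flaw of type $k$ to a cut, then it ends a past in $\CP$, so $k\ar w0$. If $w$ leads from a cut to a flaw of type $k$, then it can follow every past in $\CP$, so $0\ar wk$. Words between two flaws satisfy the relation by exactness. All flaws and cuts are congruent modulo $q$ to the $v$-positions of $x$. This proves (C3), after discarding the type $0$ if it does not occur.
\end{proof}

\section{Merging the types}\label{s:merge}

In this section, we assume that every type is exact, except possibly one type called $0$. We construct a conjugacy from $X$ onto a renewal system.

\subsection{The conjugacy}

Put $N'=2(W+T)+N+2$ and $W'=W+N'$. We use three kinds of left words.
\begin{itemize}
\item The empty word has type $v$.
\item A left word of type $0$ has length $W$ and no exact position. Let $\kappa_0$ bound the lengths of the connectors of type $0$, on both sides.
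\item A left word of exact type $k\neq v$ has length in $[W,W']$. Its start is an exact position, and is the only one at distance at least $W$ from its end. We choose its connector to be longer than $\kappa_0$.
\end{itemize}
The last choice is possible independently of $W$: for each exact type at which such words start, fix one word of length greater than $\kappa_0$ leading from it to $v$. Right words are symmetric. We use $g(t,t')$ only when $t$ and $t'$ have different types.

A position of a loop is \emph{inner} if it is more than $\kappa_0$ from both ends. Below, $\beta$ stands for any of the loops $\beta_t$, and $D$ for any word of $\Delta^*$ of length at most $2W'$. A \emph{trailer} is a word $\beta\delta D\omega$.

A \emph{left datum} is a pair $(p,t)$, where $t$ is a left word and $pc_t$ is a past ending at a $v$-position. It is \emph{admissible} if the following hold.
\begin{enumerate}[(A1)]
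\item If $t$ is empty, then $p$ does not end with a trailer.
\item If $t$ is not empty, then the carrier of $c_t$ is longer than $T$.
\item If $t$ has type $0$, then every exact position of the carrier that lies in $p$, at distance less than $T$ from the end of $p$, is within $\kappa_0$ of the start of the carrier.
\end{enumerate}
The datum is \emph{correct} if $t$ does not have type $0$, or if $j\ar{wt}0$, where $w$ is the part of $p$ after its last exact position and $j$ is the type of that position. By \eqref{split}, any earlier exact position gives the same condition.

\emph{Right data} $(t',f)$ are defined symmetrically, except that there is no analogue of (A1). An \emph{interior cut} of $x$ is a position at which $x=pt\,t'f$, with both data admissible, correct and of the same type $k\neq v$.

An admissible left datum is \emph{supported} if it is correct, or if it has type $0$ and one of the following holds.
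\begin{enumerate}[(B1)]
\item The last $N'$ positions of $p$ are not exact.
\item The carrier contains an interior cut of type $0$, with no inner exact position between this cut and the end of the carrier.
\item The carrier has no inner exact position. It is preceded by the core of a gadget whose right datum has type $0$ and is admissible and correct, and whose left datum is admissible.
\end{enumerate}
Support for right data is symmetric.

For a finite carrier, (B1) implies (B2), by (C3). If (B1) fails, then there is an exact position nearby, and \eqref{split} shows that the other conditions can be checked in a bounded window. Thus support is a local property. For a left datum, it depends only on $pc_t$ and on the information recorded by $\beta_t$.

An occurrence of a gadget is \emph{active} if both of its data are supported. The gadget mentioned in (B3) is active, since its left datum has exact type. Let $\varphi(x)$ be obtained from $x$ by replacing every active $g(t,t')$ with $tt'$.

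Active gadgets are disjoint, and (A1) and (A2) prevent them from being adjacent. So a letter of $\In(k)$ is followed in $\varphi(x)$ by a letter of $\Out(k')$, with $k\neq k'$, precisely at the positions between $t$ and $t'$. At such a position we can read $k$ and $k'$, then $t$ and $t'$, and so recover the gadget. Hence $\varphi$ is a conjugacy onto a subshift $Y$.

\subsection{Cuts}

From now on, we only consider points whose loops are all finite. A past ending at a $v$-position is \emph{blocked} if
\begin{enumerate}[(P1)]
\item it ends with $\beta\delta D$ or with a trailer; or
\item it is $pc_t\alpha\beta_t$ for a supported datum $(p,t)$.
\end{enumerate}
A future beginning at a $v$-position is \emph{blocked} if
\begin{enumerate}[(F1)]
\item it begins with a core, or with a core deprived of its initial $\alpha$, whose right datum is supported; or
\item it begins with $\delta D\omega$, followed by a core of left type $v$ whose right datum is supported.
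\end{enumerate}

A datum is \emph{eligible} if it is admissible and correct and, when its type is $v$, its past or future is not blocked. The \emph{join} of eligible data $(p,t)$ and $(t',f)$ is $p\,tt'f$ if their types agree, and $p\,g(t,t')f$ otherwise. It belongs to $X$. We place its origin $|t|$ letters after the end of $p$. A \emph{cut} of $x$ is a position at which $x$ is a join.

\begin{lemma}\label{splice2}
The image of a join under $\varphi$ has the form $\Phi^-(p,t)\,\Phi^+(t',f)$, where the past depends only on the left datum and the future only on the right datum.
\end{lemma}

\begin{proof}
The central gadget, if there is one, is active. We show that every other active gadget lies in $p$ or in $f$, and that its activity is decided by the datum on that side.

Suppose first that $t$ is empty. An active core cannot straddle the end of $p$. If the central gadget is present, this is because cores do not overlap. Otherwise it is excluded by (F1) just after $\alpha$, by (P2) just after $\beta$, and by (P1) further on.

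By (P1), no core ends at the end of $p$, so the carriers of the gadgets with cores in $p$ lie in $p$. Such a gadget could depend on the future only through (B3), and hence only through an active core that straddles the end of $p$ or starts there with left type $0$. The first possibility has been excluded. The second is excluded by (F1), since the central gadget has left type $v$.

Suppose that $t'$ is empty. As before, no active core straddles the start of $f$. Consider a core in $f$ whose right datum is supported. By (F1), it does not begin $f$, so its left carrier, if any, lies in $f$. It cannot use (B3) through a core ending at the start of $f$, by (P1) and because the central gadget has right type $v$. Finally, a trailer immediately before a core of left type $v$ cannot straddle the start of $f$, by (F2) and (P1). So (A1) is also decided by $f$.

Now suppose that $t$ is not empty. Let $\Lambda$ be the loop of the join containing the end of $p$. It is longer than $T$, and more than $\kappa$ of its letters lie in $p$. Among the gadgets to its left, only the right datum of a core immediately preceding $\Lambda$ could depend on the join, and only if that datum has type $0$. There are two cases.

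Assume that $\Lambda$ has an exact position in $p$ more than $\kappa_0$ from its start, and let $i$ be the first one. Then $i$ is inner in every join. This follows from (A3) if $t$ has type $0$, and from the lengths of $t$ and $c_t$ otherwise. So (B3) fails. Admissibility, correctness and (B1) are decided by the letters before $i$. The same is true of (B2): by (A3), the right word of an interior cut before $i$ ends at least $T$ letters before $i$, and \eqref{split} applies.

Assume that there is no such position. Then $t$ has type $0$. Admissibility is decided by $p$, because $t$ has no exact position, $W\geq T$ and $|c_t|\leq\kappa_0$. If the datum is admissible, it is supported in every join: by (B2) when $t'$ has type $0$, and by (B3) otherwise.

The case where $t'$ is not empty is symmetric. Condition (A1) causes no further dependence there, since a loop longer than $T$ is not part of a trailer.
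\end{proof}

\begin{lemma}\label{cuts2}
Every point of $X$ whose loops are all finite has a cut.
\end{lemma}

\begin{proof}
Suppose that $x$ has no cut. Then every $v$-position has a blocked past or a blocked future.

We first show that (F2) never occurs. Consider $\delta D\omega$ followed by a core as in (F2). If $\delta$ is not preceded by some $\beta$, then the position after $\delta$ is unblocked on both sides. Otherwise the core follows a trailer and violates (A1). The position after its $\beta$ is then unblocked on both sides, because the core is followed by a carrier and not by $\alpha$. Both cases are impossible.

Next, suppose that (P2) occurs. The position between $\alpha$ and $\beta_t$ has an unblocked past, so its future satisfies (F1), and the core is active. If $\beta\delta$ occurs, then the position between these loops has an unblocked future, so (P2) holds there. Thus every occurrence of $\beta\delta$ lies in an active core. It follows that each blocked past ends inside or at the end of an active core, and each blocked future starts inside or at the start of one.

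In particular, $x$ has an active gadget. If one of its data is not correct, it is supported through (B2) or (B3). The first gives a cut, and the second gives an active gadget with two correct data. So there is an active gadget with two correct data. A side of type $v$ of this gadget is not blocked, since active gadgets are never adjacent. Hence $x$ is a join at this gadget, a contradiction.
\end{proof}

\begin{proposition}\label{merge}
If $X$ has a cut system in which at most one type is not exact, then $X$ is conjugate to a renewal system.
\end{proposition}

\begin{proof}
We may assume that there are infinitely many loops. Fix a chain in each loop and refine it at all exact positions, using \eqref{split}.

Consider a long interval inside a loop, far from its ends. If it contains $N'$ consecutive positions that are not exact, then the chain gives an interior cut of type $0$ among them. Otherwise, any exact position in its middle is an interior cut. Thus there is $N_1$ such that, in loops longer than $N_1$, the chain contains interior cuts with bounded gaps, also counting the distances to the ends. Call these loops \emph{long}.

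The points without long loops form a compact set, on which being a cut is a local condition. By Lemma~\ref{cuts2}, every sufficiently long concatenation of loops that are not long therefore contains a cut, determined inside that concatenation.

Retain the interior cuts of the chains of long loops. Retain also all cuts that do not lie in a long loop and whose data have no long carrier. The retained cuts have uniformly bounded gaps. Discard some of them so that all gaps exceed a large constant and remain uniformly bounded. Let $L$ be the set of all words of $\varphi(x)$ between consecutive remaining cuts, as $x$ varies. It is finite, and a dense subset of $Y$ lies in $X(L)$. Hence $Y\subseteq X(L)$.

Let $\CP$ be the set of pasts $\Phi^-(p,t)$ of eligible left data. Let $w\in L$ come from cuts $a<b$ of $x$. Join any eligible left datum with the right datum at $a$. We claim that the left datum at $b$ remains eligible.

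Admissibility and blocking are local, so they are unchanged. Correctness is unchanged if there is an exact position between $a+W'$ and $b$. If there is none, then $a$ and $b$ belong to the chain of one long loop, and correctness follows by transitivity. This proves the claim.

By Lemma~\ref{splice2}, we obtain $\CP w\subseteq\CP$. So every word of $L^*$ occurs in $Y$, and $Y=X(L)$.
\end{proof}

\section{Conjugacy to renewal systems}\label{s:main}

In this section, we prove the characterisation and derive its consequences. The relations $\ar w$ on $\CS$ form a finite monoid. Choose $E\geq1$ such that $w^E$ and $w^{2E}$ induce the same relation for every word $w$, and put $n_0=(4E+6)M$.

\begin{theorem}\label{main}
Let $X$ be an irreducible sofic shift. The following are equivalent.
\begin{enumerate}[(i)]
\item $X$ is conjugate to a renewal system.
\item $X$ satisfies $(\mathrm S_n)$ for some $n$.
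\item $X$ satisfies $(\mathrm S_{n_0})$.
\end{enumerate}
Moreover, there is an algorithm that decides, from a finite labelled graph presenting $X$, whether these conditions hold.
\end{theorem}

\begin{proof}
(i)$\Rightarrow$(ii) Let $h:X(L)\to X$ be a conjugacy with memory and anticipation less than $s$. Consider the points $y\in X(L)$ that have a factorisation with a word boundary at the origin. For each word $u=y_{[-s,s)}$ that arises, let $\CP_u$ be the set of pasts of $h(y)$ over all such $y$ with central word $u$. Put $A_u=A(\CP_u)$.

Two such points with the same central word can be spliced at the origin, and $h$ commutes with this splice. So $A_u$ contains the future of each of these points $h(y)$. Moreover, if $i<j$ are boundaries in one factorisation of $y$, with central words $u$ and $u'$, then $\CP_u\,h(y)_{[i,j)}\subseteq\CP_{u'}$. By \eqref{pasts},
\[
A_u\ar{h(y)_{[i,j)}}A_{u'}.
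\]

We can choose $y$ with central word $u$ so that $m$ occurs in $h(y)$ on both sides of the origin. Hence $A_u\in\CS$. Inserting a word of $L$ between two distant boundaries with the same central word gives two closed paths whose lengths differ by the length of that word. So $q$ divides all the lengths in $L$. Any two central words occur in a common factorisation, so the states $A_u$ lie in one cyclic class. After composing $h$ with a power of the shift, we may assume that this class is $\CS_0$.

For a repetitive $x\in X$, select $B_x=A_u$, where $u=h^{-1}(x)_{[-s,s)}$, whenever this state is defined. Choose the other values arbitrarily. Each $h(y)$ labels a path that passes through the states $A_u$ at the boundaries of a factorisation of $y$. Deep inside a long repetitive factor these are the selected states, because $h^{-1}$ is a sliding block code. This gives $(\mathrm S_n)$ for large $n$.

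(ii)$\Rightarrow$(iii) Let $z\in\lang$. By the Fine--Wilf theorem, two maximal repetitive factors of $z$ of length at least $n_0$ overlap in fewer than $2M$ letters. Remove $2M$ letters from both ends of each to obtain disjoint \emph{segments}.

Lengthen each segment by inserting a large power of $w^E$, where $w$ is its primitive period word. This does not change the relation induced on $\CS$. So the new word lies in $\lang$ and labels a path obeying the selector with bound $n$. In each lengthened segment, far from its ends, the path visits a selected state $B_x$ twice at the same phase. Rotate $w$ to begin at this phase. Then $B_x\ar{w^c}B_x$ for some $c\geq1$, and so $B_x\ar{w^E}B_x$.

Write the original segment as $yw^iy'$, with $|y|,|y'|<|w|$. We have $i\geq4E$. Across the lengthened segment, the path has the form
\[
B\ar{yw^a}B_x\ar{w^by'}B',\qquad a,b\geq E,\quad a+b\equiv i\pmod E .
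\]
Reduce $a$ and $b$ modulo $E$ into $[E,2E)$, and insert copies of the closed path $w^E$ at $B_x$ until the exponent is $i$. The resulting path visits $B_x$ with gaps at most $EM$, and within $(2E+1)M$ of both ends of the segment. Doing this in every segment gives a path labelled $z$ that obeys the selector with bound $n_0$.

(iii)$\Rightarrow$(i) A finite irreducible shift is a renewal system. If $X$ is infinite, Proposition~\ref{exists} gives a cut system on a conjugate shift. If it has finitely many loops, we are done. Otherwise apply Propositions~\ref{one} and~\ref{merge}.

For the last statement, the graph $\CS$ and the numbers $q$, $M$ and $E$ are computable by the usual operations on finite automata. There are finitely many selectors. For each of them, obedience with bound $n_0$ is a local condition on paths, so the labels of the obeying paths form a computable regular language. It remains to test whether one of these languages is $\lang$.
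\end{proof}

Recall that $X$ is of \emph{almost finite type} \cite{Mar} if its Fischer cover is left-closing. This means that two bi-infinite paths with the same label coincide whenever they agree from some point on.

\begin{corollary}\label{AFT}
Suppose that one can choose a point in each periodic orbit of the Fischer cover, with its vertex at the origin in $\CS_0$, so that the chosen points have distinct labels. Then $X$ is conjugate to a renewal system. The converse holds if $X$ is of almost finite type.

In particular, a mixing shift of almost finite type is conjugate to a renewal system if and only if each of its periodic orbits of length $n$ lies under at most $n$ periodic orbits of the Fischer cover.
\end{corollary}

\begin{proof}
For each repetitive label of a chosen point, select the vertex of that point at the origin. The Fischer cover is right-resolving, so a path in it that reads a long repetitive word soon follows a periodic orbit. It then passes through the chosen point of that orbit within bounded time. Hence $(\mathrm S_n)$ holds for some $n$.

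For the converse, take a selector as in Theorem~\ref{main}. Consider a periodic orbit of the cover with a repetitive label. Take a word that begins with $m$, leads to this orbit and follows it for a long time. An obeying path for this word visits some $B_x$ at a position where the path in the cover is at a vertex $U\supseteq B_x$ of the orbit. This vertex lies in $\CS_0$, and we choose the corresponding point.

If two chosen points had the same label $x$, then $B_x$ would lie in two distinct vertices $U$ and $U'$. As $B_x\in\CS$, it contains a future in which $m$ occurs. Reading this future from $U$ and from $U'$, after the two periodic pasts, contradicts left-closure.

Finally, an orbit of $X$ of length at least $M$ lies under at most $|\CS|$ periodic orbits of the cover. Each of them offers at least $M/q>|\CS|$ labels, so the remaining choices can be made one at a time.
\end{proof}

\begin{corollary}\label{flow}
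Every irreducible sofic shift is flow equivalent to a renewal system.
\end{corollary}

\begin{proof}
We may assume that $X$ is infinite. Choose two periodic orbits of the Fischer cover with different images, the first having a synchronising label. Let $n_1$ and $n_2$ be their lengths. After passing to a higher block presentation, some letter $a$ occurs once on the first cycle and does not occur on the second. Let $V$ be the number of vertices of the cover, and put $\ell=n_2V$.

By symbol expansions, replace $a$ with a word of length $\ell+1$ and every other letter with a word of length $\ell$. This preserves the flow equivalence class \cite{PS}. The new Fischer cover is a quotient of the subdivided graph. It has closed paths of lengths $\ell n_1+1$ and $\ell n_2$, so its period is at most $n_2$.

Each periodic orbit of the new shift has length at least $\ell$ and lies under at most $V$ periodic orbits of the cover. Each of these offers at least $\ell/n_2=V$ labels. Thus the hypothesis of Corollary~\ref{AFT} holds.
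\end{proof}

\begin{remark}
The hypothesis of Corollary~\ref{AFT} holds for every irreducible shift of finite type, since each point then has one lift. It is not necessary in general. In the renewal system generated by $\{aaa,b,c,ca\}$, the follower sets of the words $ba^i$ and of the words $ca^i$ form two different cycles above the fixed point $a^\infty$. Both cycles can be served by the one selected state $F_b$, because $F_b\subseteq F_c$. This is why the general criterion uses inclusions in the Boolean algebra, and not only the paths of the cover.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BCGW} G.~Boava, G.~G. de~Castro, D.~Gon\c{c}alves, and D.~W. van Wyk. Algebras of one-sided subshifts over arbitrary alphabets. arXiv preprint, 2022.

\bibitem{Con} J.~H. Conway. \emph{Regular algebra and finite machines}. Chapman and Hall, London, 1971.

\bibitem{Fis} R.~Fischer. Sofic systems and graphs. \emph{Monatsh. Math.}, 80:179--186, 1975.

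\bibitem{GLS} J.~Goldberger, D.~Lind, and M.~Smorodinsky. The entropies of renewal systems. \emph{Israel J. Math.}, 75:49--64, 1991.

\bibitem{Hed} G.~A. Hedlund. Endomorphisms and automorphisms of the shift dynamical system. \emph{Math. Systems Theory}, 3:320--375, 1969.

\bibitem{HS} S.~Hong and S.~Shin. The entropies and periods of renewal systems. \emph{Israel J. Math.}, 172:9--27, 2009.

\bibitem{Joh} R.~Johansen. Is every irreducible shift of finite type flow equivalent to a renewal system? arXiv:1304.0888, 2013.

\bibitem{Kri82} W.~Krieger. On the subsystems of topological Markov chains. \emph{Ergodic Theory Dynam. Systems}, 2:195--202, 1982.

\bibitem{Kri84} W.~Krieger. On sofic systems I. \emph{Israel J. Math.}, 48:305--330, 1984.

\bibitem{LM} D.~Lind and B.~Marcus. \emph{An introduction to symbolic dynamics and coding}. Cambridge University Press, 1995.

\bibitem{Mar} B.~Marcus. Sofic systems and encoding data. \emph{IEEE Trans. Inform. Theory}, 31:366--377, 1985.

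\bibitem{PS} W.~Parry and D.~Sullivan. A topological invariant of flows on 1-dimensional spaces. \emph{Topology}, 14:297--299, 1975.

\bibitem{Res} A.~Restivo. Finitely generated sofic systems. \emph{Theoret. Comput. Sci.}, 65:265--270, 1989.

\bibitem{Wil} S.~Williams. Notes on renewal systems. \emph{Proc. Amer. Math. Soc.}, 110:851--853, 1990.

\end{thebibliography}

\end{document}
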